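\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\title{A ZFC-provable $\Pi^1_2$-singleton strictly between $0$ and $0^\#$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bs}{\bigskip}
\newcommand{\noi}{\noindent}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\head}[1]{\bigskip\centerline{\emph{#1}}\nopagebreak\bigskip}
\newcommand{\res}{{\upharpoonright}}

\begin{document}
\maketitle

Solovay's \emph{$\Pi^1_2$-singleton conjecture} was proved by Friedman in \cite{singleton}. We show that the uniqueness of such a singleton can be made a theorem of ZFC. This answers a question posed in \cite{provable}.

\bs

Write $x\le_L y$ for $x\in L[y]$. A real is a \emph{$\Pi^1_2$-singleton} iff it is the only solution of a parameter-free $\Pi^1_2$ formula. The singleton is \emph{$T$-provable} iff the formula can be chosen so that the theory $T$ proves it to have at most one solution. For example, $0^\#$ is ZFC-provable. Strictly between $0$ and $0^\#$, the best earlier result is the following.

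\begin{thm} (\cite{singleton}, \cite{provable})
If $0^\#$ exists then there is a $\Pi^1_2$-singleton $R$ with $0<_LR<_L0^\#$. It can be taken $T$-provable for a theory $T$ which is consistent with $V=L$ and has roughly the strength of an ineffable cardinal.
\end{thm}

\noi
\emph{Remark.} David \cite{david} forced a nonconstructible singleton which remains one in all set-generic extensions. Stanley \cite{stanley} forced one over the minimum model which is absolute for $\omega$-models of ZF, but is incompatible with $0^\#$. Whether $T$ can be replaced by ZFC above is also left open in \cite{book} and \cite{canonical}.

\begin{thm}\label{main}
There is a parameter-free $\Pi^1_2$ formula $\varphi$ such that ZFC proves:\\
(a) $\varphi$ has at most one solution.\\
(b) If $0^\#$ exists then $\varphi$ has a solution $R$, and $0<_LR<_L0^\#$.
\end{thm}

Carl and Schlicht \cite{canonical} call an inner model of ZFC \emph{canonical} iff it satisfies a sentence which, provably in ZFC, holds in at most one such model. They ask whether there is a canonical model strictly between $L$ and $L[0^\#]$. By Shoenfield absoluteness, the sentence ``$V=L[x]$ for a real $x$ with $\varphi(x)$'' gives one.

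\begin{cor}
If $0^\#$ exists then there is a canonical model $M$ with $L\subsetneq M\subsetneq L[0^\#]$.
\end{cor}

The formula $\varphi(x)$ will say that $x$ codes a club in each successor cardinal of $L$, subject to two requirements. The first prevents the clubs coded by different reals from meeting in a club. This gives uniqueness if $0^\#$ does not exist. The second makes $x$ refute every guess at the Silver indiscernibles which predicts a different real. This gives uniqueness if $0^\#$ exists.

The forcing is a form of Jensen coding \cite{coding}, and $\varphi$ is made $\Pi^1_2$ by David's trick \cite{david}, \cite{trick}. The guesses and the use of the Recursion Theorem are from \cite{singleton}, although we refute guesses in a different way. Nonstationary supports are used much as in \cite{fm}. Playing clubs in the successor of a singular cardinal against a square sequence of an inner model is a technique of \cite{fww}. Our sets $C^z(\nu)$ are related to indexed squares (see \cite{lhr}), and Lemma \ref{sets}(d) is modelled on a property of Montalb\'an's true stages \cite{true}.

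We develop the coding from the beginning. Besides the basic theory of $L$ and of the Silver indiscernibles, we quote two results.

\bs

\noi
\emph{Covering} (Jensen, see \cite{book}). If $0^\#$ does not exist then $(\lambda^+)^L=\lambda^+$ for every singular cardinal $\lambda$.

\bs

\noi
\emph{Pretameness} (Stanley, Friedman, see \cite{book}, \cite{hks}). Let $P$ be a definable class forcing over a countable $L_\Theta\models{}$ZFC. Suppose that for each $p\in P$ and each definable sequence $\langle D_\gamma\mid\gamma<\mu\rangle$ of dense classes, $\mu<\Theta$, there are $q\le p$ and $\langle d_\gamma\mid\gamma<\mu\rangle\in L_\Theta$ with each $d_\gamma\subseteq D_\gamma$ predense below $q$. Then $P$ satisfies the forcing theorem and preserves ZF without Power Set.

\head{The forcing}

In this part we work in $L$, or in a model $L_\Omega$ of ZFC. Infinite cardinals are called \emph{levels}. The letters $s,t$ denote finite binary strings, $x$ denotes an element of $2^\omega$, not necessarily constructible, and $z$ denotes either. ZFC$^-$ is ZFC without Power Set, with Collection.

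The forcing depends on an index $e$ for a partial recursive function, to be chosen later. A set $X\subseteq\lambda$ is \emph{$k$-homogeneous} iff it is unbounded in $\lambda$ and any two increasing $k$-tuples from $X$ satisfy the same formulas in $L_\lambda$, with ordinal parameters below both tuples. $X$ is \emph{$z$-wrong} iff for some $n$, $\{e\}(n)$ is a pair $(k,\psi)$, $X$ is $k$-homogeneous, and $L_\lambda\models\psi(s,\vec\gamma)$ for some increasing $k$-tuple $\vec\gamma$ from $X$ and some $s$ incompatible with $z$.

\bs

\noi
\emph{Hulls.} For $\eta<\Omega$ let $T_\eta$ be the iterated truth predicate of $L_\Omega$: the set of $(\zeta,\psi,y)$ with $\zeta\le\eta$ and $(L_\Omega,\in,\bigcup_{\zeta'<\zeta}T_{\zeta'})\models\psi(y)$. Let $M_\eta=(L_\Omega,\in,T_\eta)$. For $1\le\xi\le\Omega$, call $\Omega$ \emph{$\xi$-suitable} iff each $M_\eta$, $\eta<\xi$, satisfies ZFC in its language. Put
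$$H_\xi(\lambda)=\{y\mid y\text{ is definable in some }M_\eta,\ \eta<\min(\xi,\lambda),\text{ from ordinals}<\lambda\}.$$
Thus $H_0(\lambda)=\emptyset$, and $\lambda\mapsto H_\eta(\lambda)$ is definable in $M_\eta$. For $\eta<\min(\xi,\lambda)$, $H_\xi(\lambda)$ is elementary in $M_\eta$. Its transitive collapse is some $L_{\bar\Omega}$, and as $\eta+1\subseteq\lambda$, the collapse carries $T_\eta$ to the $T_\eta$ of $L_{\bar\Omega}$.

We attach a parameter $a(\Omega)$ to $\Omega$. Consider the inaccessibles $K$ of $L_\Omega$ with $L_K\prec L_\Omega$. If they have ordertype $\rho+1$ then $a(\Omega)$ is the $\rho$-th element of $L$; otherwise $a(\Omega)=\emptyset$. This is definable in $M_0$. Note:

\bs

\noi
$(*)$ \emph{If $\Theta$ is Mahlo and $a\in L_\Theta$, then $a=a(\Omega)$ for some inaccessible $\Omega<\Theta$ with $L_\Omega\prec L_\Theta$.}

\bs

We now define points, bodies and plays by one recursion on $\Omega$. The play in $L_\Omega$ is made from the bodies of $L_\Omega$, and these from the points in $L_\Omega$. A point with first coordinate $\Omega$ refers to the play in $L_\Omega$. If $\Omega$ is $\xi$-suitable, that play provides objects $q_\eta,r_\eta,t_\eta,m_\eta,K_{\eta+1}\in L_\Omega$ for $\eta<\xi$, uniformly definable in $M_\eta$ from $\eta$, where $\langle K_\eta\mid\eta\le\xi\rangle$ is increasing and continuous. Each step of the recursion is absolute, so any $L_\beta\models{}$ZFC$^-$ computes it correctly below $\beta$. Lemmas \ref{cond}--\ref{sets} are proved by induction along with the recursion.

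\bs

\noi
\emph{Points.} A \emph{point of level $\lambda$} is either the \emph{trivial} point $0_\lambda$ or a triple $\nu=(\Omega,\xi,\lambda)$ such that $\Omega$ is $\xi$-suitable, $\lambda$ is $\Omega$ or an infinite cardinal of $L_\Omega$, $\xi\le\lambda\le K_\xi$ and $L_\Omega=H_\xi(\lambda)$. Such a triple is \emph{proper} iff $\lambda<\Omega$, and then its \emph{height} $\alpha(\nu)$ is $(\lambda^+)^{L_\Omega}$. All other points of level $\lambda$ have height $\lambda$.

If $\nu$ is proper and $L_\beta\models{}$ZFC$^-$ with $\beta>\Omega$, then $\Omega$ has size $\lambda$ in $L_\beta$. So for any $L_\beta\models{}$ZFC$^-$ in which $\lambda^+$ exists,
\begin{equation}\label{height}
\nu\in L_\beta\iff\Omega<\beta\iff\alpha(\nu)<(\lambda^+)^{L_\beta}.
\end{equation}
Also $H_\eta(\lambda)\in L_\Omega$ for $\eta<\xi$. Hence a proper point is determined by its level and height, and we often identify it with its height.

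For a cardinal $\mu<\lambda$ let $\pi_\mu\nu=(\bar\Omega,\min(\xi,\mu),\mu)$, where $L_{\bar\Omega}$ is the collapse of $H_\xi(\mu)$, and let $\pi_\mu0_\lambda=0_\mu$. Then $\pi_\rho\pi_\mu=\pi_\rho$ for $\rho<\mu$. Let $\mathrm{Th}(\nu)\subseteq\lambda$ be the set of G\"odel codes of those $(\eta,\psi,\vec\gamma)$ with $\eta<\xi$, $\vec\gamma<\lambda$ and $M_\eta\models\psi(\vec\gamma)$. Then $\mathrm{Th}(\pi_\mu\nu)=\mathrm{Th}(\nu)\cap\mu$. A transitive model of ZFC$^-$ which contains $\mathrm{Th}(\nu)$ can collapse the term model, and so contains $\nu$.

Define $C^z(\nu)=\{\lambda\}$ if $\nu$ is not proper. For proper $\nu=(\Omega,\xi,\lambda)$, use the play in $L_\Omega$:
$$C^z(\nu)=\{\alpha(\nu)\}\cup
\begin{cases}
C^z(r_\eta(\lambda))&\text{if }\xi=\eta+1\text{ and }t_\eta\subseteq z,\\
C^z(q_\eta(\lambda))&\text{if }\xi=\eta+1\text{ and }t_\eta\not\subseteq z,\\
\bigcup_{\eta<\xi}C^z(q_\eta(\lambda))&\text{if $\xi$ is a limit.}
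\end{cases}$$
Let $B^z(\nu)$ consist of the ordinals $\gamma$ and $\gamma+1+\zeta$, where $\gamma<\gamma'$ are consecutive elements of $C^z(\nu)$ and $\zeta\in\mathrm{Th}(\gamma')$. The $\gamma$'s are exactly the multiples of $\lambda$ in $B^z(\nu)$. Say that \emph{$t$ gives $i$ the value $1$ (respectively $0$) at $\nu$} iff $\lambda\le i<\alpha(\nu)$ and $i\in B^{t'}(\nu)$ for every (respectively no) $t'\supseteq t$.

The \emph{channels at $\lambda$} are the ordinals $i<\lambda^{++}$. Those below $\lambda^+$ are identified, in $L$-order, with the pairs $(X,\ell)$ of subsets of $\lambda$ and are called \emph{pair channels}. The others are \emph{bit channels}. Let $f_i$ be the $i$-th function from $\lambda^+$ to $2$. A point $(\Omega,\eta+1,\lambda)$ \emph{uses $i$ under $z$} iff the set $m_\eta(\lambda)$ of its play contains some $(t,f)$ with $t\subseteq z$ and $f\subseteq f_i$. Other points use no channel.

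\bs

\noi
\emph{Bodies.} A \emph{body} $u$ assigns to each level $\lambda$ a point $u(\lambda)$ of level $\lambda$ and two sets $S_u(\lambda)$, $A_u(\lambda)$ of pairs $(t,i)$, $i$ a channel at $\lambda$. These pairs are called \emph{silenced} and \emph{active} respectively, and $t$ is the \emph{tag} of $(t,i)$. We require:

\begin{itemize}
\item[(B1)] For all large $\lambda$ the point is trivial and both sets are empty, so $u$ can be regarded as a set. If $\lambda>\omega$ is a limit cardinal then $u(\mu)=\pi_\mu u(\lambda)$ for all large $\mu<\lambda$.
\item[(B2)] $S_u(\lambda)$ and $A_u(\lambda)$ are disjoint, of size at most $\lambda$, and closed under lengthening tags. Only pair channels occur in $A_u(\lambda)$. If $(t,(X,\ell))\in S_u(\lambda)$ then $X$ is $t$-wrong. If $(t,i)\in S_u(\lambda)$ for a bit channel $i$, then $t$ gives $i$ the value $0$ at $u(\lambda^+)$.
\item[(B3)] If $K$ is inaccessible then $\{\lambda<K\mid S_u(\lambda)\ne\emptyset\}$ is nonstationary. So is $\{\lambda\in K\setminus X\mid(X\cap\lambda,\ell\cap\lambda)$ occurs in $A_u(\lambda)\}$, for all $X,\ell\subseteq K$.
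\end{itemize}

\noi
We write \emph{$v\le_su$ at $\lambda$} iff:
\begin{itemize}
\item $\alpha(u(\lambda))\in C^s(v(\lambda))$;
\item each pair in $S_u(\lambda)$ (in $A_u(\lambda)$) whose tag extends $s$ is in $S_v(\lambda)$ (in $A_v(\lambda)$);
\item if $(t,i)\in S_u(\lambda)$ and $t\supseteq s$, then no element of $C^t(v(\lambda))$ above $\alpha(u(\lambda))$ uses $i$ under $t$.
\end{itemize}
If no level is mentioned, all levels are meant. By Lemma \ref{sets}(a), $\le_s$ is transitive and implies $\le_t$ for $t\supseteq s$, and a value given by $t\supseteq s$ at $u(\lambda)$ is still given at $v(\lambda)$.

\bs

\noi
\emph{Conditions.} For $i<\omega_1$ let $b_i\subseteq\omega$ be the set of codes of initial segments of the $i$-th element of $2^\omega$. A condition in $P$ is a triple $p=(s_p,F_p,u_p)$, where $u_p$ is a body and $F_p$ is a finite set of ordinals to which the \emph{stem} $s_p$ gives the value $0$ at $u_p(\omega)$. We often write $p$ for $u_p$. Put $r\le p$ iff $s_r\supseteq s_p$, $F_r\supseteq F_p$, $s_r$ has no new $1$ in $\bigcup_{i\in F_p}b_i$, and $u_r\le_{s_r}u_p$. For a body $u$, $r\le u$ means $u_r\le_{s_r}u$. The phrase ``up to $\lambda$'' restricts the comparison of bodies to levels $\le\lambda$, and ``above $\lambda$'' restricts it to levels $>\lambda$.

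Let $r\res\lambda$ consist of $\lambda$, $s_r$, $F_r$ and the levels $\le\lambda$ of $r$. For a body $v$ let $r\oplus_\lambda v$ be $r\res\lambda$ followed by the levels of $v$ above $\lambda$, after deleting those $(t,i)\in S_r(\lambda)$, $i$ a bit channel, for which $t$ does not give $i$ the value $0$ at $v(\lambda^+)$. This is a condition. Since values persist,
\begin{equation}\label{splice}
r\le w\text{ up to }\lambda\ \text{ and }\ v\le_{s_r}w\text{ above }\lambda\quad\Longrightarrow\quad r\oplus_\lambda v\le w.
\end{equation}

\noi
\emph{The play in $L_\Omega$.} If $a(\Omega)$ is a pair whose first coordinate is a body, let $q_0$ be that body. Otherwise $q_0$ is trivial everywhere. $K_0$ is the least level with $a(\Omega)\in L_{K_0}$.

Suppose $q_\eta$ is given. If $\eta=\mu+\zeta$ with $\mu=|\eta|\ge\omega$, the $\zeta$-th element of $L$ is a pair $(\psi,y)$, and some condition $r\le q_\eta$ satisfies $L_\Omega\models\psi(r,y,a(\Omega))$, then $r_\eta$ is the least such $r$. Otherwise $r_\eta=(\emptyset,\emptyset,q_\eta)$. Put
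$$t_\eta=s_{r_\eta}{}^\frown0.$$
The extra digit is what yields Lemma \ref{sets}(d). Let $K_{\eta+1}$ be the least level above $K_\eta$ with $r_\eta,H_\eta(K_\eta)\in L_{K_{\eta+1}}$. The sets $S,A$ of $q_{\eta+1}$ are those of $q_\eta$, enlarged at each level $\lambda\in(\eta,K_{\eta+1}]$ by the following steps, in order.

\begin{itemize}
\item[(P1)] Add the silenced and the active pairs of $r_\eta$ whose tags extend $t_\eta$.
\item[(P2)] Suppose $\lambda<K_\eta$ and $\lambda\in H_\eta(\lambda)$. Silence each $(t,i)$ such that $i\in H_\eta(\lambda)$ and $t$ gives $i$ the value $0$ at $q_\eta(\lambda^+)$. For each $X\subseteq\lambda$ in $H_\eta(\lambda)$, take the least $\ell$ such that $(X,\ell)$ occurs in no active pair, and silence $(t,(X,\ell))$ whenever $X$ is $t$-wrong.
\item[(P3)] Suppose $\lambda<K_\eta$ and there is still no silenced pair at $\lambda$. Make $(t,(X\cap\lambda,\ell\cap\lambda))$ active for all $t$ and all sets of ordinals $X,\ell\in H_\eta(\lambda)$ with $\lambda\in X$.
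\end{itemize}

\noi
Call $(t,i)$ \emph{due} at $\lambda$ iff it is active in $q_\eta$, or $i\in H_\eta(\lambda)$ and $t$ gives $i$ the value $1$ at $q_\eta(\lambda^+)$. Take the least $\gamma<\lambda^+$ such that $i\mapsto f_i\res\gamma$ is injective on the channels of the pairs which are due or now silenced. Put
$$m_\eta(\lambda)=\{(t,f_i\res\gamma)\mid(t,i)\text{ is due at }\lambda\}.$$
At limit stages take unions of the sets $S$, $A$ and of the $K_\eta$. Finally, for $\xi\ge1$ and $\lambda\le K_\xi$ let
$$q_\xi(\lambda)=(\bar\Omega,\min(\xi,\lambda),\lambda),\quad\text{where $L_{\bar\Omega}$ is the collapse of }H_\xi(\lambda),$$
and let $q_\xi$ be trivial above $K_\xi$. Note that level $\lambda$ does not change after stage $\lambda$.

\begin{lem}\label{cond}
Let $\Omega$ be $\xi$-suitable, $\lambda\le K_\xi$ a level of $L_\Omega$, $\bar\xi=\min(\xi,\lambda)$, and $c:H\to L_{\bar\Omega}$ the collapse of $H=H_\xi(\lambda)$.\\
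(a) $c$ carries the first $\bar\xi$ steps of the play in $L_\Omega$ to those of the play in $L_{\bar\Omega}$, and $(\bar\Omega,\bar\xi,\lambda)$ is a point.\\
(b) If $u\in H$ is a body then $c(u)(\lambda)=u(\lambda)$. If moreover $\lambda\notin H$ then $S_u(\lambda)=\emptyset$.
\end{lem}

\pf (a) The first statement holds by elementarity. For the second we need only check that $\lambda$ is at most the $K_{\bar\xi}$ of $L_{\bar\Omega}$. We have $\lambda\le K_{\bar\xi}$, since $K_\lambda\ge\lambda$. If $\lambda\le K_{\eta+1}$ for some $\eta<\bar\xi$, then $\lambda\le c(K_{\eta+1})$. Otherwise $\bar\xi$ is a limit, $\lambda=K_{\bar\xi}$ and $H=\bigcup_{\eta<\bar\xi}H_\eta(K_\eta)=L_\lambda$, so $c$ is the identity.

(b) If $\lambda\in H$ then $H\cap L_{\lambda^+}$ is transitive, so $c$ fixes $u(\lambda)$. If $H=L_\lambda$ then $u$ is trivial at $\lambda$. In the remaining case let $K$ be the least ordinal of $H$ above $\lambda$. Then $H\cap K=\lambda$, so $K$ is regular, and as $\lambda$ is a cardinal, $K$ is inaccessible. Each club of $K$ in $H$ contains $\lambda$, so $S_u(\lambda)=\emptyset$ by (B3). The threshold in (B1) for $K$ lies in $H$, so $u(\lambda)=\pi_\lambda u(K)$. If $u(K)=(\Omega',\xi',K)$, then by elementarity $H\cap L_{\Omega'}$ is the $H_{\xi'}(\lambda)$ of $L_{\Omega'}$, and $c(\xi')=\min(\xi',\lambda)$. Thus $\pi_\lambda u(K)=c(u(K))=c(u)(\lambda)$, which also holds if $u(K)$ is trivial. $\Box$

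\begin{lem}\label{play}
If $\Omega$ is $(\xi+1)$-suitable then $q_\xi$ is a body of $L_\Omega$. For $\eta<\xi$ we have $q_\xi\le_\emptyset q_\eta$, and $q_\xi\le_{t_\eta}r_\eta$ above $\eta$. If $\Omega$ is inaccessible, the same holds in $L$ for $\xi=\Omega$.
\end{lem}

\pf By induction on $\xi$. Lemma \ref{cond}(a) and $\pi_\mu q_\xi(\lambda)=q_\xi(\mu)$ for $\mu<\lambda\le K_\xi$ give (B1). By Lemma \ref{cond}(b), for $\xi\le\lambda\le K_\xi$ the three clauses defining $C^z$ hold for $\nu=q_\xi(\lambda)$ with the $q_\eta,r_\eta$ of the play in $L_\Omega$ itself. This gives the first requirement of both orderings, and the second holds by construction.

Next consider (B2). Fewer than $\lambda^+$ steps affect level $\lambda$, and each adds at most $\lambda$ pairs. Values persist. Step (P1) keeps $S$ and $A$ disjoint, because the pairs of $q_\eta$ with tags extending $t_\eta$ are already pairs of $r_\eta$. Steps (P2) and (P3) do so by design.

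For (B3) fix an inaccessible $K$. Step $\eta$ affects only levels above $\eta$, so by taking diagonal unions it suffices to treat a single step $\eta<K$. For (P1) use (B3) for $r_\eta$. For (P2) note that $H_\eta(\lambda)\cap K=\lambda$ for club many $\lambda<K$. Suppose (P3) activates $(X\cap\lambda,\ell\cap\lambda)$ for stationarily many $\lambda\in K\setminus X$. For each such $\lambda$ there is $X'\in H_\eta(\lambda)$ with $\lambda\in X'$ and $X'\cap\lambda=X\cap\lambda$. By Fodor's lemma one $X'$ serves for unboundedly many $\lambda$. Then $X'\cap K=X$, although these $\lambda$ lie in $X'\setminus X$.

It remains to check the third requirement of the orderings. As $r_\eta\le q_\eta$ and limit points use no channel, we need only see that $q_{\eta+1}(\lambda)$, $\lambda>\eta$, respects the pairs silenced at $\lambda$ in $q_\eta$, and those silenced in $r_\eta$ with tags extending $t_\eta$. If $\lambda\notin H_{\eta+1}(\lambda)$ there are none, by Lemma \ref{cond}(b). Otherwise the collapse fixes $m_\eta(\lambda)$. By the choice of $\gamma$, a violation would then give a pair which is both due and silenced in $q_{\eta+1}$, contrary to (B2). $\Box$

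\bs

For nonempty $t$ let $t^-$ be $t$ without its last digit.

\begin{lem}\label{sets}
Let $\nu$ be a point of level $\lambda$.\\
(a) $C^z(\nu)$ is closed, with minimum $\lambda$ and maximum $\alpha(\nu)$. It increases with $z$, and $C^x(\nu)=\bigcup_nC^{x\res n}(\nu)$. Each $\gamma>\lambda$ in $C^z(\nu)$ is a proper point, and $C^z(\gamma)=C^z(\nu)\cap(\gamma+1)$. It is a limit point of $C^z(\nu)$ iff its second coordinate is a limit.\\
(b) For each $i$ there is $n$ such that, for $z$ of length at least $n$, whether $i\in B^z(\nu)$ depends only on $z\res n$.\\
(c) If $t$ is the longest common initial segment of $x\ne x'$, then $C^x(\nu)\cap C^{x'}(\nu)=C^t(\nu)$.\\
(d) If $\gamma\in C^{t^-}(\nu)$, $\delta\in C^t(\nu)$ and $\gamma<\delta$, then $\gamma\in C^{t^-}(\delta)$.\\
(e) If $\nu=(\Omega,\xi,\lambda)$ is proper and $\xi$ is a limit, then $C^\emptyset(\nu)\cap\alpha(\nu)$ is cofinal in $\alpha(\nu)$ and has a final segment of ordertype at most $\lambda$. Also $K_\xi=\Omega$.
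\end{lem}

\pf By induction on $\alpha(\nu)$. We may assume that $\nu=(\Omega,\xi,\lambda)$ is proper.

Let $\xi$ be a limit. Then $\lambda<K_\xi$, for otherwise $H_\xi(\lambda)=L_\lambda$. So for large $\eta<\xi$ we have $H_\eta(\lambda)\in L_{K_{\eta+1}}$ and $\alpha(q_\eta(\lambda))=H_\eta(\lambda)\cap\lambda^+$. Hence $K_\xi=\Omega$ and these heights are cofinal in $\alpha(\nu)$. No $t_\eta$ is empty, so
$$C^\emptyset(\nu)\cap\alpha(\nu)=C^\emptyset(q_0(\lambda))\cup\{\alpha(q_\eta(\lambda))\mid\eta<\xi\}.$$
This proves (e). By Lemma \ref{play} the sets $C^z(q_\eta(\lambda))$ end-extend one another, so (a)--(d) follow by induction.

Let $\xi=\eta+1$, and write $q,r$ for $q_\eta(\lambda),r_\eta(\lambda)$. Both have height below $\alpha(\nu)$ by (\ref{height}). If $z\supseteq t_\eta^-$ then $C^z(q)$ is an initial segment of $C^z(r)$. This gives (a) and (b) by induction. In (c) the only new case is that $t_\eta$ is an initial segment of $x$, say, and not of $x'$. Then $C^x(r)\cap C^{x'}(q)=C^x(q)\cap C^{x'}(q)$, and induction applies. In (d) we may assume $\delta<\alpha(\nu)$. If $t_\eta\not\subseteq t$, apply induction to $q$. If $t_\eta\subseteq t$ then $t_\eta^-\subseteq t^-$, so $C^{t^-}(q)\subseteq C^{t^-}(r)$. Thus $\gamma\in C^{t^-}(r)$ and $\delta\in C^t(r)$, and we apply induction to $r$. $\Box$

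\head{The formula}

A \emph{$z$-thread} at $\lambda$ is an unbounded set $E\subseteq[\lambda,(\lambda^+)^L)$ such that each $\gamma>\lambda$ in $E$ is a proper point with $E\cap(\gamma+1)=C^z(\gamma)$. Threads are closed.

\begin{lem}\label{threads}
Suppose that $\lambda$ is a cardinal of $L$ and $(\lambda^+)^L$ is regular in $V$. Then there is at most one real $x$ for which an $x$-thread at $\lambda$ exists.
\end{lem}

\pf By Lemma \ref{sets}(c), threads for two different reals intersect in a $t$-thread for some finite $t$. We show by induction on the length of $t$ that there is no $t$-thread $E$.

If $t=\emptyset$, take an indecomposable $\alpha>\lambda$ in $E$ such that $E\cap\alpha$ has ordertype $\alpha$. This contradicts Lemma \ref{sets}(e).

If $t\ne\emptyset$, let $E'$ be the set of $\gamma\in E$ such that $\gamma\in C^{t^-}(\delta)$ for all $\delta>\gamma$ in $E$. If $E'$ is unbounded then it is a $t^-$-thread, contrary to induction. So for each large $\gamma\in E$ choose $g(\gamma)>\gamma$ in $E$ with $\gamma\notin C^{t^-}(g(\gamma))$. Let $\alpha$ be a large limit point of $E$ which is closed under $g$. By Lemma \ref{sets}(e) there is $\gamma\in C^{t^-}(\alpha)\cap\alpha$ for which $g(\gamma)$ is defined. As $g(\gamma)\in C^t(\alpha)$, this contradicts Lemma \ref{sets}(d). $\Box$

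\bs

Let $N$ be a transitive model of ZFC$^-$ of height $\beta$, and let $x\in N$. A \emph{level of $N$} is an infinite cardinal of $L_\beta$ which is not the largest one. Computing cardinals, points, channels and threads in the sense of $L_\beta$, define sets $E_\lambda\subseteq[\lambda,\lambda^+)$ in $N$ by recursion on these levels. Once $E_\lambda$ is defined, call a channel at $\lambda$ \emph{loud} iff the points in $E_\lambda$ which use it under $x$ are unbounded in $\lambda^+$.

\begin{itemize}
\item $E_\omega$ is the set of multiples $i$ of $\omega$ in $[\omega,\omega_1)$ such that $x$ takes the value $1$ infinitely often on $b_i$.
\item $E_{\lambda^+}$ is the set of multiples of $\lambda^+$ which are loud bit channels at $\lambda$.
\item For a limit level $\lambda>\omega$, $E_\lambda$ consists of $\lambda$ and the heights of the proper points $\nu$ of level $\lambda$ such that $\alpha(\pi_\mu\nu)\in E_\mu$ for all large $\mu<\lambda$.
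\end{itemize}

\noi
Let $\sigma(x)$ be the conjunction of the following first-order statements about $N$.

\begin{itemize}
\item[$(\sigma1)$] At every level $\lambda$, $E_\lambda$ is an $x$-thread.
\item[$(\sigma2)$] At all but finitely many levels $K$ which are inaccessible in $L_\beta$: for each $x$-wrong $X\subseteq K$ in $L_\beta$ there are $\ell\subseteq K$ and a club $C\subseteq K$ of levels, both in $L_\beta$, such that $(X,\ell)$ is not loud at $K$, but $(X\cap\lambda,\ell\cap\lambda)$ is loud at every $\lambda\in C\cap X$.
\end{itemize}

\noi
The formula $\varphi(x)$ says: \emph{every countable transitive model of ZFC$^-$ containing $x$ satisfies $\sigma(x)$.} It is $\Pi^1_2$. By L\"owenheim--Skolem it implies $\sigma(x)$ in uncountable transitive models of ZFC$^-$ as well.

\head{Generic reals are solutions}

Let $\lambda$ be a level of $L_\Omega\models{}$ZFC. An \emph{$x$-system over $(\Omega,\lambda)$} is a nonempty set $U$ of bodies of $L_\Omega$ with the following property. For all $u,v\in U$ and $y\in L_\Omega$ there are $s\subseteq x$ and consecutive bodies $q_\eta,q_{\eta+1}\in U$ of some play such that
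$$\eta<\lambda,\qquad q_\eta\le_su,v,\qquad y\in H_\eta(\lambda)\cap L_{K_\eta}.$$
Here the play may be that of $L_\Omega$, or of $L_{\Omega'}$ for an inaccessible $\Omega'$ of $L_\Omega$. We call this a \emph{step for $y$}. If $(\Omega,\xi,\lambda)$ is a proper point and $\xi$ is a limit, then by Lemmas \ref{play} and \ref{sets}(e), $\{q_\eta\mid\eta<\xi\}$ is an $x$-system over $(\Omega,\lambda)$ for \emph{every} real $x$.

For levels $\mu\ge\lambda$ put $E^U_\mu=\bigcup_{u\in U}C^x(u(\mu))$ and $B^U_\mu=\bigcup_{u\in U}B^x(u(\mu))$. In the next lemma cardinals are those of $L_\Omega$, and loudness refers to the sets $E^U_\mu$.

\begin{lem}\label{system}
Let $U$ be an $x$-system over $(\Omega,\lambda)$ and $\mu\ge\lambda$.\\
(a) $E^U_\mu$ is an $x$-thread. A bit channel $i$ at $\mu$ is loud iff $i\in B^U_{\mu^+}$.\\
(b) If $\mu>\lambda$ is inaccessible then the requirement of $(\sigma2)$ holds at $\mu$.\\
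(c) Let $\mu>\lambda$ be a limit cardinal, $\gamma\in E^U_\mu$, and $\nu'$ the next point of $E^U_\mu$. There is a point $\nu$ of level $\mu$ and height $\gamma$ such that $\alpha(\pi_\rho\nu)$ and $\alpha(\pi_\rho\nu')$ are consecutive in $E^U_\rho$ for all large $\rho<\mu$.\\
(d) Let $\mu>\lambda$ be a limit cardinal and $\nu\in L_\Omega$ a proper point of level $\mu$. Then $\alpha(\nu)\in E^U_\mu$ iff $\alpha(\pi_\rho\nu)\in E^U_\rho$ for all large $\rho<\mu$.
\end{lem}

\pf (a) For $\gamma<\mu^+$, a step for $(\gamma,\mu^+)$ has $\alpha(q_\eta(\mu))=H_\eta(\mu)\cap\mu^+>\gamma$. As $U$ is directed, $E^U_\mu$ is a thread. Suppose $t\subseteq x$. If $(t,i)$ is silenced in a member of $U$, then $i$ is not loud, by the definition of $\le_s$. If $(t,i)$ is active in a member of $U$, then $i$ is loud, because it is due, with a tag contained in $x$, at steps reaching arbitrarily high in $\mu^+$.

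Let $i$ be a bit channel, and take a step for $(i,\gamma,\mu^{++})$. By Lemma \ref{sets}(b) some $t\subseteq x$ gives $i$ a value at $q_\eta(\mu^+)$, and the value is $1$ iff $i\in B^U_{\mu^+}$. If it is $0$ then (P2) silences $(t,i)$. If it is $1$ then $q_{\eta+1}(\mu)$ uses $i$ under $x$ and lies above the arbitrary ordinal $\gamma<\mu^+$.

(b) Let $X\subseteq\mu$ be $x$-wrong. A step for $(X,\mu)$ silences some $(t,(X,\ell))$ with $t\subseteq x$. Now take a step for $(X,\ell,\mu)$. By (B3) there is a club $C$ of levels in $(\lambda,\mu)$ at which $q_{\eta+1}$ silences nothing. At each $\rho\in C\cap X$, (P3) activates $(X\cap\rho,\ell\cap\rho)$ with all tags.

(c), (d) Let $\nu$ and $\nu^*=(\Omega^*,\xi^*,\mu)$ be points of level $\mu$, with $\nu^*$ proper. We first show that for all large $\rho<\mu$:

\bs

\noi
(i) If $\alpha(\nu)<\alpha(\nu^*)$ then $\alpha(\pi_\rho\nu)<\alpha(\pi_\rho\nu^*)$.\\
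(ii) If $\nu$ is proper and $\alpha(\nu)\in C^x(\nu^*)$ then $\alpha(\pi_\rho\nu)\in C^x(\pi_\rho\nu^*)$.

\bs

\noi
For (i), $\nu$ and its projections form a body of $L_{\Omega^*}$, which lies in $H_{\xi^*}(\rho)$ for large $\rho$. By Lemma \ref{cond}(b), $\pi_\rho\nu$ belongs to the collapse of this hull, and (\ref{height}) applies. For (ii) use induction on $\alpha(\nu^*)$. If $\nu\ne\nu^*$ then $\alpha(\nu)\in C^x(u(\mu))$, where $u$ is one of the $q_\eta,r_\eta$ occurring in the clause which defines $C^x(\nu^*)$. By induction and (B1), $\alpha(\pi_\rho\nu)\in C^x(u(\rho))$ for large $\rho$. By Lemma \ref{cond}, $C^x(u(\rho))\subseteq C^x(\pi_\rho\nu^*)$ for large $\rho$.

The forward direction of (d) follows from (ii) and (B1). In (c), $\nu'$ has the form $(\Omega',\eta+1,\mu)$. Let $u$ be the $q_\eta$ or $r_\eta$ occurring in the definition of $C^x(\nu')$, and let $\nu=u(\mu)$. For large $\rho$ we have $\alpha(\pi_\rho\nu')\in E^U_\rho$, and by Lemma \ref{cond} its predecessor there is $\alpha(u(\rho))=\alpha(\pi_\rho\nu)$. Finally, a proper point outside $E^U_\mu$ lies strictly between consecutive elements of $E^U_\mu$. By (c) and (i) the same is true of its projections for large $\rho$. This completes (d). $\Box$

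\begin{lem}\label{local}
Let $U$ be an $x$-system over $(\Omega,\lambda)$, and let $N$ be a transitive model of ZFC$^-$ of height $\beta\le\Omega$ with $x\in N$. Assume one of the following.\\
(I) $\lambda$ is a level of $N$, $(\lambda^+)^{L_\beta}=(\lambda^+)^{L_\Omega}$ and $E^N_\lambda=E^U_\lambda$.\\
(II) $\lambda=\omega$, and an infinite $i<\omega_1^{L_\Omega}$ is in $B^U_\omega$ iff $x$ is $1$ infinitely often on $b_i$.\\
Then $N$ satisfies $\sigma(x)$ restricted to the levels $\ge\lambda$.
\end{lem}

\pf By induction on $\Omega$. Let $\mu\ge\lambda$ be the least level of $N$, if there is one, such that $\alpha=(\mu^+)^{L_\beta}$ is less than $(\mu^+)^{L_\Omega}$. By Lemma \ref{system}(a), (d), (\ref{height}) and induction on $\rho$,
$$E^N_\rho=E^U_\rho\cap(\rho^+)^{L_\beta}$$
for the levels $\rho$ of $N$ from $\lambda$ up to and including $\mu$, or for all levels $\rho\ge\lambda$ of $N$ if there is no $\mu$. So $(\sigma1)$ holds at these levels other than $\mu$, and the requirement of $(\sigma2)$ holds at those other than $\lambda,\mu$. If there is no $\mu$ we are done.

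We claim that $E^U_\mu$ is unbounded in $\alpha$. Otherwise let $\gamma$ be its largest element below $\alpha$, and $\nu'$ the next point. If $\mu$ is $\omega$ or a successor, then $B^U_\mu\cap\alpha\in N$, by (II) or Lemma \ref{system}(a). As $\gamma+\mu<\alpha$, we get $\mathrm{Th}(\nu')\in N$. If $\mu>\omega$ is a limit, take $\nu$ from Lemma \ref{system}(c). It lies in $L_\beta$. From $\nu$ and the sets $E^N_\rho$, $N$ finds $\pi_\rho\nu'$ for all large $\rho<\mu$. The union of the theories of these points is $\mathrm{Th}(\nu')$, which is thus again in $N$. In both cases $\nu'\in L_\beta$, so $\alpha(\nu')<\alpha$ by (\ref{height}), a contradiction.

So $\alpha$ is a limit point of $E^U_\mu$, and is the height of a point $(\Omega',\xi,\mu)$ with $\xi$ a limit. By (\ref{height}), $\beta\le\Omega'<\Omega$. The play of this point is an $x$-system $U'$ over $(\Omega',\mu)$ with $E^{U'}_\mu=E^U_\mu\cap\alpha=E^N_\mu$. Thus (I) holds for $U'$, and induction takes care of the levels $\ge\mu$. $\Box$

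\bs

The conditions $r_\eta$ in a play serve to reduce dense classes.

\begin{lem}\label{reduce}
Work in $L$. Let $\Omega$ be inaccessible, $\mu<\Omega$ a level, and $q=q_{\mu^+}$ in the play in $L_\Omega$. Let $D\subseteq P\cap L_\Omega$ be definable over $L_\Omega$ from $a(\Omega)$ and an element of $L_{\mu^+}$. Suppose that $r\in P$, $r\le q$ up to $\mu^+$, and $r\oplus_{\mu^+}q$ has an extension in $D$. Then there are $r'\le r$ and $\eta<\mu^+$ such that
$$r_\eta\in D,\qquad r'\le r_\eta\text{ up to }\mu,\qquad q\le_{s_{r'}}r_\eta\text{ above }\mu.$$
\end{lem}

\pf Let $w\in D$ extend $r\oplus_{\mu^+}q$. By (\ref{splice}), $w\le q$. Let $y$ be $w\res\mu$ with $S_w(\mu)$ left out. Then $y\in L_{\mu^+}$. So at some stage $\eta\in[\mu,\mu^+)$ the play asks for a condition in $D$ below $q_\eta$ which yields the same $y$. Since $w$ is one, so is $r_\eta$. By Lemma \ref{play}, $q\le_{t_\eta}r_\eta$ above $\mu$, where $t_\eta=s_w{}^\frown0$.

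Form $w'$ from $w$ by lengthening the stem to $t_\eta$ and adding the pairs of $S_{r_\eta}(\mu)$ whose tags extend $t_\eta$. None of these is active, as $A_w(\mu)=A_{r_\eta}(\mu)$. The values $0$ which they require at $r_\eta(\mu^+)$ persist at $q(\mu^+)$, and so at $r(\mu^+)$ and $w(\mu^+)$. Hence $w'$ is a condition, and the added pairs survive in $r'=w'\oplus_\mu r$. This $r'$ is as required. $\Box$

\begin{lem}\label{generic}
Let $\Theta$ be countable and Mahlo in $L$. Let $G$ be a filter on $P\cap L_\Theta$ meeting every dense class definable over $L_\Theta$, and let $R$ be the union of its stems.\\
(a) $R$ is a nonconstructible real.\\
(b) $L_\Theta[G]$ satisfies ZF without Power Set, and for no $L$-cardinal $\mu$, $\omega\le\mu<\Theta$, does it contain a map of $\mu$ onto $(\mu^{++})^L$.\\
(c) $\sigma(R)$ holds in each transitive model of ZFC$^-$ of height $\le\Theta$ containing $R$.
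\end{lem}

\pf (a) A finite union of $b_i$'s is coinfinite, so any stem can be extended to disagree with a given constructible real.

(b) Let $\langle D_\gamma\mid\gamma<\mu\rangle$ be a sequence of dense classes definable from $y$, and let $p$ be a condition. By $(*)$ choose $\Omega$ with $a(\Omega)=(u_p,(y,\mu))$. Then $p'=(s_p,F_p,q_{\mu^+})$ extends $p$. By Lemma \ref{reduce}, $D_\gamma\cap\{r_\eta\mid\eta<\mu^+\}$ is predense below $p'$ for each $\gamma$. This gives pretameness. It also shows that densely many conditions confine the range of a given name for a function from $\mu$ to the ordinals to a set of size $\mu^+$.

(c) Given $p$ and $y$, choose $\Omega$ with $a(\Omega)=(u_p,y)$. Then $(s_p,F_p,q_2)\le(s_p,F_p,q_1)\le p$ and $y\in H_1(\omega)\cap L_{K_1}$. So by genericity the bodies of the conditions in $G$ form an $R$-system $U$ over $(\Theta,\omega)$. For $\omega\le i<\omega_1^L$, it is dense for the stem to give $i$ a value. If the value is $0$ we can put $i$ into $F$. If it is $1$ then $i$ is never in $F$, and as the $b_i$ are almost disjoint we can always add another $1$ in $b_i$. Thus (II) holds, and Lemma \ref{local} applies. $\Box$

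\head{A generic from $0^\#$}

Assume that $0^\#$ exists. Cardinal successors in this part are those of $L$. Let $I$ be the class of Silver indiscernibles and $\kappa=i_0<i_1<\cdots$ its first $\omega$ elements. Let $j:L\to L$ be the elementary embedding which sends each $i_n$ to $i_{n+1}$ and fixes the other indiscernibles. Its critical point is $\kappa$. List the Skolem terms of $L$ recursively as $\tau_0,\tau_1,\ldots$, each occurring infinitely often. Let $h_n\in L$ be the function $y\mapsto\tau_n(y,i_0,i_1,\ldots)$ on $[\kappa]^{<\omega}$.

Suppose that the condition $p$ is trivial above $\kappa^+$ and has no silenced or active pairs at $\kappa^+$. Then $j(p)$ agrees with $p$ below $\kappa$, and silences nothing at $\kappa$ by (B3). By (B1), $j(p)(\kappa)=\pi_\kappa j(p(\kappa))$. This equals $p(\kappa)$: if $p(\kappa)=(\Omega,\xi,\kappa)$, the relevant hull is $j[L_\Omega]$. Let $p^*$ be $j(p)$ with the silenced and active pairs of $p$ at $\kappa$ added.

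We define conditions $p_0\ge p_1\ge\cdots$ of this form, with stems $s_n$, so that each $p_n^*$ is a condition extending $p_n$. Let $p_0=(\emptyset,\emptyset,q_\kappa)$, for the play in $L_\kappa$. Given $p_n$, proceed as follows.

\begin{itemize}
\item[1.] Let $\Theta$ be an $i_k$ above those used to define $p_n^*$ and $h_n$. Take the least $\Omega$ given by $(*)$ with $a(\Omega)=(u_{p_n^*},h_n)$, and consider the play in $L_\Omega$.
\item[2.] Let $v$ be the body with the point $j(p_n)(\kappa^+)$ at $\kappa^+$ and nothing else. Put $p_n'=(s_n,F_{p_n},q_\kappa)\oplus_\kappa v$. Then $p_n'\le p_n$ by (\ref{splice}).
\item[3.] If some $r\le p'_n$ agrees with $p_n'$ above $\omega$ and has $r\res\omega\in h_n(\emptyset)$, take the least one. Otherwise let $r=p_n'$. Obtain $p_{n+1}$ from $r$ by deleting the silenced pairs at $\kappa$ whose tags do not extend $s_r$.
\end{itemize}

Each $p_n$ is defined in $L$ from $i_0,\ldots,i_{k_n-1}$, where $1\le k_0\le k_1\le\cdots$. Assign a default value in case the construction breaks down. Then $k_n$ and the defining formula are computed from $e$ and $n$ by a purely syntactic recursion. So is a formula $\psi_n(s,v_0,\ldots,v_{k_n-1})$ saying that $s$ is the stem of the condition so defined. By the Recursion Theorem, \emph{fix $e$ such that $\{e\}(n)=(k_n,\psi_n)$ for all $n$.} This determines $P$ and $\varphi$. The choice of $e$ does not require $0^\#$.

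\begin{lem}\label{continue}
For each $n$, $p_n^*$ is a condition extending $p_n$.
\end{lem}

\pf By induction on $n$. We have $\alpha(p_n(\kappa^+))\in C^{s_n}(j(p_n)(\kappa^+))$. This is trivial for $n=0$, and follows from $j(p_n)\le j(p_{n-1})$ otherwise. All tags in $S_{p_n}(\kappa)$ extend $s_n$. So the only possible obstacle is a pair $(t,(X,\ell))$ at $\kappa$ which is silenced in $p_n$ and active in $j(p_n)$.

Suppose there is one. Then $X$ is $t$-wrong, as witnessed by some $\{e\}(m)=(k_m,\psi_m)$. By the second part of (B3) for $p_n$, $\kappa\in j(X)$. Hence $j^{k_m}(X)$ contains $X\cup\{i_0,\ldots,i_{k_m-1}\}$, and it is $k_m$-homogeneous. So each increasing $k_m$-tuple from $X$ has the same type in $L$ as $(i_0,\ldots,i_{k_m-1})$, over the ordinals below it. In particular the string incompatible with $t$ is $s_m$. As $t\supseteq s_n$, we must have $m>n$.

Let $Y$ be the Skolem hull in $L$ of $\kappa\cup\{i_0,\ldots,i_{k_n-1}\}$. Since $S_{p_n}(\kappa)\in Y$ has size at most $\kappa$, $X\in Y$. As $k_m\ge k_n$, the type of $(i_0,\ldots,i_{k_n-1})$ over $\kappa$ is definable from $X$ and $L_\kappa$, and so belongs to $Y$. From this type one defines the transitive collapse of $Y$, and hence the ordinal $Y\cap\kappa^+<\kappa^+$. Then this ordinal belongs to itself, a contradiction. $\Box$

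\bs

For $K\in I$ let $p_n[K]$ be defined like $p_n$, from $K$ and larger indiscernibles. By remarkability it does not matter which larger ones are used. For finite nonempty $y\subseteq I$, let $g_n(y)$ be $p_n[\max y]$ with the silenced and active pairs of $p_n[K]$ at $K$ added, for each $K\in y$. Thus $p_n^*=g_n(\{i_0,i_1\})$. By Lemma \ref{continue} and indiscernibility, $g_n(y)$ is a condition, and $g_m(y')\le g_n(y)$ whenever $m\ge n$ and $y'\supseteq y$.

\begin{lem}\label{meets}
Let $\Theta$ be a limit point of $I$. The conditions $g_n(y)$, $y\subseteq\Theta$, generate a filter on $P\cap L_\Theta$ which meets every dense class definable over $L_\Theta$.
\end{lem}

\pf Call these conditions \emph{generators}. As $L_\Theta\prec L$, it suffices to find a generator in each open dense $D\subseteq P$ definable in $L$ from an element of $L_\Theta$. Say that $g$ \emph{reduces $D$ to $\lambda$} iff each $r\le g$ has an extension $r'$ with $r'\oplus_\lambda g\in D$. By (\ref{splice}) this property passes to extensions of $g$. It implies:

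\bs

\noi
$(**)$ \emph{If $r\le g$ up to $\lambda^+$, then some $r'\le r$ agrees with $r$ above $\lambda$ and has $r'\oplus_\lambda g\in D$.}

\bs

\noi
Indeed, extend $r\oplus_{\lambda^+}g\le g$ to $r''$ with $r''\oplus_\lambda g\in D$, and put $r'=r''\oplus_\lambda r$. Values at $g(\lambda^+)$ persist at $r(\lambda^+)$, so $r'\oplus_\lambda g\le r''\oplus_\lambda g$.

Some generator reduces $D$ to some $\lambda<\Theta$. To see this, take $\lambda<K\in I\cap\Theta$ with the parameter of $D$ in $L_\lambda$, and let $g=p_0[K]$. If $r\le g$, Lemma \ref{reduce} applies to the play in $L_K$, the level $\lambda$ and $D\cap L_K$. By (\ref{splice}) it gives $r'\le r$ with $r'\oplus_\lambda g\le r_\eta\in D$.

Let $\lambda$ be least such that some generator $g=g_n(y)$ reduces $D$ to $\lambda$. Put
$$Z=\{r\res\lambda\mid r\in P,\ r\oplus_\lambda g\in D\}.$$

\noi
\emph{Claim.} $\lambda=\omega$.

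\bs

\noi
\emph{Proof of Claim.} Suppose not. Let $K$ be the least indiscernible $\ge\lambda$, and let $K'<K''<\cdots$ be the next ones. We may assume $K,K'\in y$. As $Z\in L_{K'}$, there are $m\ge n$ and a finite $y_0\subseteq I\cap K$ with $Z=\tau_m(y_0,K,K',K'',\ldots)$. Let $\mu$ be the largest element of $\{\omega\}\cup y_0\cup(y\cap K)$. Then $\mu<\lambda$. We show that $g'=g_{m+1}(y)$ reduces $D$ to $\mu$, a contradiction.

Consider step $m$ of the construction, with $K,K',\ldots$ in place of $i_0,i_1,\ldots$. It uses a play in some $L_\Omega$ which starts from $g_m(\{K,K'\})$. Let $q=q_{\mu^+}$ in this play. The set $D^*=\{w\in P\cap L_\Omega\mid w\res\lambda\in Z\}$ is definable from $a(\Omega)$ and $y_0\in L_{\mu^+}$.

Let $r\le g'$. Then $r\le q$ up to $\mu^+$, as $\mu^+<K$. At the levels in $(\mu,K^+]$, $g$ agrees with $g_n(\{K,K'\})$, so $q\le_{s_r}g$ there. Hence $r\oplus_{\mu^+}q\le g$ up to $\lambda^+$, and by $(**)$ this condition has an extension in $D^*$. Lemma \ref{reduce} gives $r'\le r$ and $w\in D^*$ such that $r'\le w$ up to $\mu$ and $q\le_sw$ above $\mu$, where $s=s_{r'}$.

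We check that $g'\le_sw\oplus_\lambda g$ above $\mu$. Above $\lambda$ this holds because $g'\le g$. At the levels in $(\mu,\lambda]$ it holds because $q_K\le_\emptyset q\le_sw$, provided that no needed pair at $K$ was deleted in part 2 of step $m$. This matters only if $\lambda=K$. In that case let $(t,i)$ be silenced at $K$ in $w\oplus_Kg$, with $t\supseteq s$ and $i$ a bit channel. Then $t$ gives $i$ the value $0$ at $g(K^+)=p_n[K'](K^+)$, hence at $p_m[K'](K^+)$. So $(t,i)$ was not deleted.

By (\ref{splice}), $r'\oplus_\mu g'\le w\oplus_\lambda g\in D$. This proves the Claim.

\bs

Now $Z\in L_\kappa$, so $Z=h_m(\emptyset)$ for some $m\ge n$. As $p_m'\le g$ up to $\omega_1^L$, $(**)$ shows that the first alternative holds in part 3 of step $m$. Thus $g_{m+1}(y)\le p_{m+1}\oplus_\omega g\in D$. $\Box$

\bs

\noi
\emph{Proof of Theorem \ref{main}(b).} Let $R=\bigcup_ns_n$. It is recursive in $0^\#$. By Lemma \ref{meets}, Lemma \ref{generic} applies to $R$ at every countable limit point $\Theta$ of $I$, and these are unbounded in $\omega_1$. So $R\notin L$ and $\varphi(R)$ holds. Also $\omega_2^L$ is uncountable in $L_{\omega_1}[R]$, hence in $L[R]$. Therefore $0^\#\notin L[R]$. $\Box$

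\head{Uniqueness}

\noi
\emph{Proof of Theorem \ref{main}(a).} We argue in ZFC, with the cardinals of $V$. Let $N=H(\aleph_{\omega+2})$. If $\varphi(x)$ holds then $N\models\sigma(x)$.

Suppose that $0^\#$ does not exist, and let $\lambda=\aleph_\omega$. By Covering, $(\lambda^+)^L$ is regular. By $(\sigma1)$ each solution $x$ has an $x$-thread at $\lambda$. So by Lemma \ref{threads} there is at most one solution.

Suppose that $0^\#$ exists and that $x\ne R$ is a solution. Choose $n$ with $s_n$ incompatible with $x$, and put $k=k_n$. Let $K$ be one of $\aleph_1,\aleph_2,\ldots$ at which the requirement of $(\sigma2)$ holds for $x$ in $N$. Fix indiscernibles $\delta_1<\cdots<\delta_k$ above $K$. Let $X$ be the set of $\gamma<K$ such that $(\gamma,\delta_1,\ldots,\delta_k)$ and $(K,\delta_1,\ldots,\delta_k)$ have the same type in $L$ over the ordinals below $\gamma$. Then $X\in L$ and $I\cap K\subseteq X$. For $\gamma_1<\cdots<\gamma_l$ in $X$, $1\le l\le k$, the tuples
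\begin{gather*}
(\gamma_1,\ldots,\gamma_l,\delta_1,\ldots,\delta_{k-l}),\qquad
(\gamma_1,\ldots,\gamma_{l-1},K,\delta_1,\ldots,\delta_{k-l}),\\
(\gamma_1,\ldots,\gamma_{l-1},\delta_1,\ldots,\delta_{k-l+1})
\end{gather*}
have the same type over the ordinals below $\gamma_1$. So each increasing $k$-tuple from $X$ has the type of $(\delta_1,\ldots,\delta_k)$ over the ordinals below it. As $L_K\prec L$, $X$ is $k$-homogeneous and its $k$-tuples satisfy $\psi_n(s_n,\cdot)$. Thus $X$ is $x$-wrong. Let $\ell$ and $C$ be given by $(\sigma2)$.

Take $Y\prec N$ containing $x,0^\#,K,X,\ell,C$ and $I\cap K^+$, such that $Y\cap K$ is an ordinal $\lambda<K$. Let $c:Y\to\bar N$ be the transitive collapse. Then $\lambda\in C\cap I\subseteq C\cap X$, so in $N$ the channel $(X\cap\lambda,\ell\cap\lambda)$ is loud at $\lambda$. But this channel is $c(X,\ell)$, so by elementarity it is not loud at $\lambda$ in $\bar N$.

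Now $c(I\cap K^+)$ is an unbounded set of indiscernibles for $L_{c(K^+)}$ which generates that model and has theory $0^\#$. Hence $L_{c(K^+)}\prec L$. So the levels of $\bar N$ up to $\lambda$, and their successors, are the true cardinals of $L$. It follows that $N$ and $\bar N$ compute from $x$ the same sets $E_\mu$, $\mu\le\lambda$, and the same loud pair channels at $\lambda$. This is a contradiction. $\Box$

\bs

\noi
\emph{Remark.} A Mahlo cardinal suffices for the consistency of ``$\varphi$ has a nonconstructible solution and $0^\#$ does not exist''. Make an $L$-Mahlo cardinal $\Theta$ countable and apply Lemma \ref{generic}. The model $L_\Theta[R]$ has unboundedly many cardinals, so it satisfies ZFC. It satisfies $\varphi(R)$, and $\omega_2^L$ is uncountable in it.

\bs

\noi
\emph{Question.} Assume that $0^\#$ exists. Is every $\Pi^1_2$-singleton $R<_L0^\#$ ZFC-provable?

\end{document}
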